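# Non-existence of bounded solutions and formation of vacuum for the relativistic Euler system with Synge energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Cauchy problem of the one-dimensional relativistic Euler system for monatomic and diatomic gases with Synge energy. Although its Riemann problem is well understood, the Cauchy problem turns out to be unsolvable in the class of bounded functions. For generic continuous data away from vacuum, no entropy solution is bounded near any point of the initial line. Bounded solutions also fail to exist for some data of arbitrarily small total variation, with bounded entropy, whose density vanishes at one point. Finally, a vacuum can form in finite time, without shocks, from continuous data arbitrarily close to a constant state. The proofs rest on a cascade of focusing compression waves crossing weakly layered gas, and they apply also to the classical polytropic gas.

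## 1. Introduction

A basic question for hyperbolic conservation laws is whether bounded data produce a bounded solution. Using the Riemann problem as a building block, Glimm [8] gave a positive answer for data of small total variation. For two equations much less is needed. Glimm and Lax [9] treated data that are only small in $L^\infty$ (see also [1]), and isentropic gas dynamics is solvable for arbitrary bounded data, vacuum included [7, 16].

To our knowledge, the literature has no such theory for the three equations of full gas dynamics, and no counterexample; see the survey [2]. Blow-up and resonant amplification are known for specially built systems [11, 12]. For classical solutions of a polytropic gas, the density stays bounded [4] and cannot vanish in finite time [3], provided the entropy has finite total variation.

We consider this question in the relativistic framework. Take $c=k_B/m=1$ and write the velocity as $v=\tanh w$. The field equations are

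$$\mathbf u_t+\mathbf F(\mathbf u)_x=0,\qquad \mathbf u=(D,M,E),\qquad \mathbf F=(Dv,\ Mv+p,\ M),\tag{1.1}$$

where $D=\rho\cosh w$, $M=(e+p)\sinh w\cosh w$ and $E=(e+p)\cosh^2w-p$. Kinetic theory closes the system with the Synge relations

$$p=\rho\theta,\qquad e=\rho\Big(3\theta+\frac{K_i(1/\theta)}{K_{i+1}(1/\theta)}\Big).\tag{1.2}$$

Here $\theta$ is the temperature, $K_i$ are the modified Bessel functions, and $i=1$ (monatomic gas) or $i=0$ (diatomic gas). The entropy $S$ is defined by $\theta\,dS=d(e/\rho)+p\,d(1/\rho)$.

For the massless law $e=3p$, Smoller and Temple [21] and Wissman [23] proved global existence for data of arbitrary finite variation. Bounded solutions of barotropic models were constructed in [5]. For (1.2), Ruggeri, Xiao and Zhao [20] solved the Riemann problem and determined when it contains a vacuum. Radial self-similar solutions were obtained in [19].

To formulate our results, put $h=-DS$, with $h=0$ at the vacuum $\mathbf u=0$. Let $I$ be an open interval. An *entropy solution* on $I\times[0,t_0)$ is a measurable $\mathbf u$, vacuum allowed, such that $\mathbf u$ and $h$ are locally integrable, and (1.1) and $h_t+(hv)_x\le0$ hold in distributions with the initial terms $\mathbf u_0$ and $h(\mathbf u_0)$.

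**Theorem 1.1.** *Let $X$ be the Banach space of bounded continuous data $(\log p_0,w_0,S_0):\mathbb R\to\mathbb R^3$. For all data in a dense $G_\delta$ subset of $X$, every entropy solution on any set $I\times[0,t_0)$ satisfies*

$$\operatorname{ess\,sup}p=\infty,\qquad \operatorname{ess\,sup}v=1,\qquad \operatorname{ess\,inf}p=0.$$

*In particular, no bounded entropy solution exists, even locally.*

**Theorem 1.2.** *For every $\bar S$ and $\epsilon>0$ there are continuous data, smooth and with $\rho_0>0$ for $x\ne0$, such that*

$$\|\mathbf u_0\|_\infty+TV(\mathbf u_0)+TV(v_0)+\|S_0-\bar S\|_\infty<\epsilon,$$

*and $E$ is essentially unbounded for every entropy solution on $I\times[0,t_0)$ with $0\in I$.*

In the next two theorems $(\bar p,\bar w,\bar S)$ is any non-vacuum constant state, $\epsilon,T>0$ are arbitrary, and the data satisfy

$$\|(\log p_0-\log\bar p,\ w_0-\bar w,\ S_0-\bar S)\|_\infty+TV(\log p_0,w_0)<\epsilon.\tag{1.3}$$

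**Theorem 1.3.** *There is a continuous, entropy-conserving weak solution on $\mathbb R\times[0,T)$, with $\rho>0$, $p,v\in C^1$ and data satisfying (1.3), such that $\rho(x_n,t_n)\to0$ for a sequence with $t_n\to T$. The points $(x_n,t_n)$ lie on particle paths issuing from a bounded interval.*

All three results come from the construction behind the following one.

**Theorem 1.4.** *For every $p_*>0$ there is a $C^\infty$ non-vacuum solution on $\mathbb R\times[0,T]$, equal to the constant state outside a bounded set and with data satisfying (1.3), which at an interior point takes the value $(p_*,w_*,\bar S)$. Here $w_*$ depends only on $p_*$ and the constant state, and $w_*\to\infty$ as $p_*\to\infty$.*

**Remark 1.1.** Theorems 1.3 and 1.4 hold also for the classical polytropic gas, with $w=v$. For that gas, the conclusion of Theorems 1.1 and 1.2 is that no entropy solution with bounded velocity exists; see Section 5.5. For the massless gas, in contrast, (1.3) keeps $p$ and $v$ close to their constant values for all time [21]. A positive rest mass thus changes the answer at every temperature.

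The mechanism is the following. A centred compression wave can be steered, by an arbitrarily small change, into any increasing profile at a very small scale. At that scale we place a weakly layered gas, which turns the profile into a new centred compression wave that is 5% higher. We then repeat the process on top of the state left by the previous wave.

Cumulation in strongly layered media was proposed on physical grounds by Zababakhin [24]. Our layers are of Goupillaud type [10], and their transmission follows the O'Doherty–Anstey formula [17], of which we prove the version needed here. The use of space as the evolution variable comes from control theory [14] and from Temple and Young [22].

## 2. Entropy principle, main field and relative entropy

Let $c_s^2=\partial p/\partial e|_S$ and $e_p=c_s^{-2}$. We use the following facts, proved for both gases in [20] (see also [19]):

$$c_V>0,\qquad c_s^2=\frac{c_p}{c_V}\frac p{e+p}<\frac13,\qquad (e+p)e_{pp}<2e_p(e_p-1).\tag{2.1}$$

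The main field is

$$\mathbf u'=\theta^{-1}\big((e+p)/\rho-\theta S,\ \sinh w,\ -\cosh w\big).$$

It ranges over the convex set $\mathbb R\times\{u_3'<-|u_2'|\}$. By [18] and (2.1), the potential $h'(\mathbf u')=\mathbf u'\cdot\mathbf u-h=D$ has gradient $\mathbf u$ and positive definite Hessian. Hence $\mathbf u'\mapsto\mathbf u$ is a diffeomorphism onto an open set, and

$$h(\mathbf u)\ge\mathbf z\cdot\mathbf u-h'(\mathbf z)\quad\text{for every value }\mathbf z\text{ of the main field}.\tag{2.2}$$

This holds also for $\mathbf u=0$. Set $h(\mathbf u|\tilde{\mathbf u})=h(\mathbf u)-h(\tilde{\mathbf u})-\tilde{\mathbf u}'\cdot(\mathbf u-\tilde{\mathbf u})$. The next lemma is Dafermos's estimate [6], without a boundedness assumption on $\mathbf u$.

**Lemma 2.1.** *Let $\tilde{\mathbf u}$ be a smooth non-vacuum solution on $\mathbb R\times[0,T]$, constant outside a bounded set. There are $c,c_1,C>0$ such that*

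$$h(\mathbf u|\tilde{\mathbf u})\ge c\min\{|\mathbf u-\tilde{\mathbf u}|^2,|\mathbf u-\tilde{\mathbf u}|\},\tag{2.3}$$

*and every entropy solution on $I\times[0,t_0)$, with $I\supset[-R,R]$ and $t_0>T$, satisfies*

$$\int_{|x|\le R-c_1t}h(\mathbf u|\tilde{\mathbf u})\,dx\le C\int_{|x|\le R}h(\mathbf u_0|\tilde{\mathbf u}_0)\,dx\quad\text{for a.e. }t\le T.$$

*Proof.* In (2.2) take $\mathbf z=\tilde{\mathbf u}'+a(\mathbf u-\tilde{\mathbf u})/|\mathbf u-\tilde{\mathbf u}|$ with $a$ small. This gives $h(\mathbf u|\tilde{\mathbf u})\ge a|\mathbf u-\tilde{\mathbf u}|-Ca^2$, and (2.3) follows. The standard computation gives

$$\partial_th(\mathbf u|\tilde{\mathbf u})+\partial_xq\le-\partial_x\tilde{\mathbf u}'\cdot\mathbf G,$$

where

$$q=hv-\tilde h\tilde v-\tilde{\mathbf u}'\cdot(\mathbf F-\tilde{\mathbf F}),\qquad \mathbf G=\mathbf F-\tilde{\mathbf F}-D\mathbf F(\tilde{\mathbf u})(\mathbf u-\tilde{\mathbf u}).$$

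Both $q$ and $\mathbf G$ are quadratic near $\tilde{\mathbf u}$. Away from $\tilde{\mathbf u}$ we use $|\mathbf F|\le C|\mathbf u|$ and $|hv|\le|h|\le h(\mathbf u|\tilde{\mathbf u})+C(1+|\mathbf u|)$. With (2.3) this gives $|q|+|\mathbf G|\le c_1h(\mathbf u|\tilde{\mathbf u})$ everywhere. Integrate over the trapezoid and apply Gronwall's inequality. ∎

## 3. The system in Lagrangian coordinates

### 3.1. Characteristic form

Define the mass coordinate by $dm=D(dx-v\,dt)$, and put $P=\log p$ and $V=(P,w)$. For smooth flows $S=S(m)$. The derivative along the flow and the derivative orthogonal to it are

$$d_0=\cosh w\,\partial_t,\qquad d_1=\sinh w\,\partial_t+\rho\,\partial_m.$$

The remaining equations are $d_0p+c_s^2(e+p)d_1w=0$ and $(e+p)d_0w+d_1p=0$. Equivalently,

$$\partial_\pm P\pm Z\,\partial_\pm w=0,\qquad\partial_\pm=\partial_m+\mu_\pm\partial_t,\tag{3.1}$$

with

$$Z=\frac{(e+p)c_s}p,\qquad\mu_\pm=\frac{\sinh w\pm c_s^{-1}\cosh w}\rho,\qquad\mu_-<0<\mu_+.$$

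We also write (3.1) as $V_m+A(V,S(m))V_t=0$. Conversely, a solution of (3.1) gives a solution of (1.1) through the closed form $dx=v\,dt+dm/D$.

We treat $m$ as the evolution variable and solve towards the left. In this direction $+$ characteristics run backward in time and $-$ characteristics run forward in time.

### 3.2. Genuine nonlinearity and Riemann invariants

Fix the constant state $\bar V=(\bar P,\bar w)$, $\bar S$. Put

$$\Pi(P)=\int_{\bar P}^P\frac{dP'}{Z(P',\bar S)},\qquad s=\Pi(P)-(w-\bar w),\qquad\Gamma=\{s=0\}.$$

**Proposition 3.1.** *(i) For each $P$, the function $Z(P,\cdot)$ is not constant on any interval. (ii) Along $\Gamma$, $w\to\infty$ as $P\to\infty$. (iii) Along $\Gamma$, $d\mu_+/dP<0$.*

*Proof.* $Z$ is an analytic function of $\theta$ alone, and (2.1) gives $\theta^{-1/2}\le Z\le4+\theta^{-1}$. Since $\theta$ increases with $S$ at fixed $P$, and with $P$ at fixed $S$, (i) and (ii) follow.

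Let $\lambda_3=\tanh(w+\operatorname{artanh}c_s)$. Along $\Gamma$ we have $1/\mu_+=D(\lambda_3-v)$ and $d(Dv)=\lambda_3\,dD$. Hence $d(1/\mu_+)=D\,d\lambda_3$. The last inequality in (2.1) says that $d\lambda_3/dP>0$. ∎

Let $r$ be the function of $w+\Pi(P)$ for which $\mu_+=e^{-r}$ on $\Gamma$. Then $(r,s)$ are coordinates near $\Gamma$, and $\bar V=(\bar r,0)$. Where $S=\bar S$, the system reads $\partial_+r=\partial_-s=0$.

Following Lax [13], choose $f_\pm(r,s)$ with $f_+(r,0)=0$ and

$$\partial_sf_+=\frac{\partial_s\mu_+}{\mu_+-\mu_-},\qquad \partial_rf_-=\frac{\partial_r\mu_-}{\mu_--\mu_+}.$$

Then $y_+=e^{f_+}r_t$ and $y_-=e^{f_-}s_t$ satisfy $\partial_\pm y_\pm=k_\pm(r,s)y_\pm^2$, with $k_+(r,0)=e^{-r}$. On a characteristic followed to the left from a point $Q$, therefore,

$$y_\pm=\frac{y_\pm(Q)}{1+y_\pm(Q)\int_m^{m_Q}k_\pm\,dm'}.\tag{3.2}$$

### 3.3. Focusing waves

A *focusing signal* is a function $g\in C^\infty[0,T]$, with values in $r(\Gamma)$ and equal to $\bar r$ near $0$, such that

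$$(T-t)g'(t)\le1,\quad\text{with equality exactly on a nondegenerate compact interval }J_g\subset(0,T).$$

Write $g(J_g)=[r_1,r_1+H]$. We call $r_1$ the *foot* and $H$ the *height*. Extend $g$ by $\bar r$ to negative times. The signal emits from a line $m=m_0$ the simple wave

$$s=0,\qquad r=g(\alpha)\ \text{ on }\ t=\alpha+(m-m_0)e^{-g(\alpha)},\qquad r_t=\frac{g'(\alpha)}{1-(t-\alpha)g'(\alpha)}.\tag{3.3}$$

For $m\ge m_0$ and $t\le T$, the denominator is positive unless $t=T$ and $\alpha\in J_g$. Moreover $(T-\alpha)e^{g(\alpha)}$ is constant on $J_g$. Thus (3.3) gives the following.

**Lemma 3.1.** *The wave is smooth on $[m_0,\infty)\times[0,T]$ except at one point $Q_*=(m_*,T)$, its focus. As $Q_*$ is approached, $r_t\to+\infty$. Along $m=m_*$ we have $r\to r_1$ and $(T-t)r_t<1$. Along $t=T$, $m<m_*$, we have $r\to r_1+H$.*

A *configuration* is a pair $(S,V)$ with the following properties.

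- $S$ is smooth, and $S-\bar S$ has compact support in some half-line $(-\infty,m_0)$.
- On $m\ge m_0$, $V$ is the wave emitted by a focusing signal.
- $V$ is a smooth solution of (3.1) on $(\mathbb R\times[0,T])\setminus\{Q_*\}$, and $V=\bar V$ for $m\ll0$.

### 3.4. Transmission through a layered gas

A *layer* is a smooth function $\Sigma$ on an interval $[0,L]$, equal to $\bar S$ near both ends. For $V_0\in\Gamma$ consider the linear system

$$\mathcal Y_m+A(V_0,\Sigma(m))\mathcal Y_\xi=0.\tag{3.4}$$

Prescribe the $(r,s)$-components of $\mathcal Y$ at $m=L$ to be $(y(\xi),0)$, and let $\mathcal Ly$ be its components at $m=0$. These are the incident wave needed to transmit $y$, and the reflected wave. For some $\ell$ and $C$,

$$\mathcal L1=(1,0),\qquad|\mathcal Ly(\xi)|\le C\sup_{|\xi'-\xi|\le\ell}|y(\xi')|.\tag{3.5}$$

Put $W(\xi)=(1+\xi^2)^{-1}$.

**Proposition 3.2.** *There is an absolute constant $c_*>0$ with the following property. Let $V_0\in\Gamma$ and let $\epsilon,\eta,\nu>0$ be small. There are layers of two types, A and B, with $|\Sigma-\bar S|\le\epsilon$, each with a smooth function $Y$, such that:*

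*(a) $Y$ and all its derivatives are $O(W)$, $\int Y>0$, and $Y\le1$ with equality exactly on a compact interval $J$;*

*(b) $(F,G)=\mathcal LY$ satisfies $\inf F/W>0$ and $|G|\le\eta$;*

*(c) the numbers $\lambda=|J|/\int Y$ and $\varsigma=\int_{-\infty}^{\min J}Y\big/\int Y$ satisfy*

$$\lambda\ge1.05,\quad0<\varsigma\le2\nu\quad\text{(type A)},\qquad\lambda\ge0.3,\quad\varsigma\le-c_*\quad\text{(type B)}.$$

The proof is given in Appendix 2.

## 4. Refocusing of a compression wave

We call a configuration $(\hat S,\hat V)$ a *$\vartheta$-modification* of $(S,V)$ if:

- $\hat S-S$ is supported in $(m_*,m_*+\vartheta)$, and the foci are at most $\vartheta$ apart;
- $|\hat V-V|+|\hat V_t-V_t|\le\vartheta$ on $\mathbb R\times[0,T-\vartheta]$;
- $TV\big((\hat V-V)(\cdot,0)\big)\le\vartheta$.

**Proposition 4.1.** *Let $V_0=(r_0,0)\in\Gamma$, let $\epsilon,\nu$ be small, and choose type A or B. There are a layer $\Sigma$ of this type, with $|\Sigma-\bar S|\le\epsilon$, and constants $H_0,C>0$ with the following property. Suppose that a configuration has $|r_1-r_0|\le H_0$ and $H\le H_0$. Then for every $\vartheta>0$ it has a $\vartheta$-modification, obtained by inserting a rescaled copy of $\Sigma$, whose foot and height satisfy*

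$$|\hat r_1-r_1-\varsigma H|+|\hat H-\lambda H|\le CH^{3/2}.\tag{4.1}$$

*The same $\Sigma,H_0,C$ serve for all systems (3.1) whose coefficients are sufficiently close in $C^\infty$ near $\{V_0\}\times[\bar S-\epsilon,\bar S+\epsilon]$.*

*Proof.* **Step 1: the constants.** Fix a small rectangle $\mathcal K_0$ around $V_0$ in the $(r,s)$ plane on which $k_+>0$. Consider a $-$ characteristic that starts at time $t$, carries states in $\mathcal K_0$, and stops by time $T$. Its length in $m$ is $O(T-t)$. Hence there is $\eta>0$, depending only on $\mathcal K_0$, such that

$$(T-t)|s_t|\le2\eta\ \text{ at its starting point}\ \Longrightarrow\ \text{the denominator in (3.2) is at least }1/2.\tag{4.2}$$

Take $\Sigma,Y$ from Proposition 3.2 with this $\eta$, and put

$$\delta=(H-H^{3/2})\Big/\int Y.$$

Unless stated otherwise, constants in $O(\cdot)$ depend only on $\mathcal K_0,\Sigma,Y$.

We construct a sequence of modifications depending on $\sigma_j\to0$ and $\kappa_j\to0$, where $\kappa_j$ is taken as small as needed after $\sigma_j$ is chosen. We drop the index $j$. The symbol $o(1)$ refers to $j\to\infty$, with the old configuration fixed.

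**Step 2: the new signal.** Let $\tilde g(t)=r(m_*,t)$ for $t<T$, and put $b(t)=\tilde g(t-\sigma)$. By Lemma 3.1,

$$(T-t)b'<1\ \text{ on }[0,T],\qquad b(T)\to r_1,\qquad b'(t)\to\infty\ \text{ as }(t,\sigma)\to(T,0).$$

Choose $d>0$ such that $\tilde g'>0$ and $|\tilde g-r_1|\le\delta$ on $[T-3d,T)$. Choose $R$ such that $J\subset(-R,R)$ and $|Y|\le1/4$ outside $(-R,R)$. Fix three smooth functions:

- $\psi$ has compact support, and $\psi(\xi)=\xi$ on $[-R,R]$;
- $0\le\chi\le1$, with $\chi=1$ for $\xi\le-R-1$ and $\chi=0$ for $\xi\ge-R$;
- $0\le\omega\le1$, with $\omega=0$ for $t\le T-3d$ and $\omega=1$ for $t\ge T-2d$.

With $\xi=(t-T)/\kappa+1/\delta$, define $\hat g$ on $\mathbb R$ by $\hat g(0)=\bar r$ and

$$\hat g'(t)=\chi(\xi)b'(t)+\frac\delta\kappa\,\omega(t)\frac{Y(\xi)}{1-\delta\psi(\xi)}.\tag{4.3}$$

Since $T-t=\kappa(1-\delta\xi)/\delta$,

$$(T-t)\hat g'=\chi\,(T-t)b'+\omega\,Y\frac{1-\delta\xi}{1-\delta\psi}.$$

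For $|\xi|\le R$ this equals $Y(\xi)$. For $|\xi|>R$ the second term is at most $1/3$ if $H_0$ is small. For fixed $\sigma$, the first term is at most $1/2$ in a neighbourhood of $T$. Outside that neighbourhood the first term stays below $1$ by a fixed amount, while the second tends to $0$ with $\kappa$. Thus $\hat g$ is a focusing signal, with equality exactly for $\xi\in J$.

For $t\ge T-2d$, integration of (4.3) gives

$$\hat g(t)=b(\min\{t,T\})+\delta\int_{-\infty}^\xi Y+O(\delta^2)+o(1).\tag{4.4}$$

This proves (4.1).

**Step 3: crossing the layer.** Put $\hat S(m)=\Sigma((m-m_*)/\kappa)$ on $[m_*,m_*+\kappa L]$, and $\hat S=S$ elsewhere. To the right of the layer take the wave emitted by $\hat g$. Inside the layer solve (3.1) leftwards from the data $(\hat g,0)$. Lemma A.2, applied in the variables $((m-m_*)/\kappa,\xi)$, shows that this solution exists for $0\le t\le T$. Write $(\hat r,\hat s)(t)$ for its trace on $m=m_*$.

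On compact subintervals of $[0,T)$ we have $\hat g\to\tilde g$ in $C^1$ and $\kappa\hat g''\to0$. By (A.1),

$$(\hat r,\hat s)\to(\tilde g,0)\quad\text{in }C^1_{\rm loc}[0,T),\tag{4.5}$$

and the same holds uniformly across the layer.

Now let $t\in[T-d,T]$. By (4.4), the data lie within $O(H_0)$ of $V_0$. On windows of fixed length in $\xi$, their first two $\xi$-derivatives are $O(\kappa b'+\delta W)$, and $b'$ is constant up to a factor $1+o(1)$.

If $\xi\le-R-1-\ell$, then (3.5) gives $\mathcal L(\kappa\chi b')=\kappa b'(1,0)+o(\kappa b')$. In the remaining range $-R-1-\ell\le\xi\le1/\delta$ we have $\kappa b'=o(\delta W)$. Hence (A.2) yields, in both ranges,

$$\kappa(\hat r',\hat s')=\kappa b'(1,0)+\delta(F,G)+O(H_0)(\kappa b'+\delta W).\tag{4.6}$$

We have $F\ge cW$, $|G|\le\min\{\eta,CW\}$ and $(T-t)b'<1$. For small $H_0$ it follows from (4.6) and (A.1) that

$$\hat r'\ge\tfrac12b',\qquad(T-t)|\hat s'|\le2\eta,\qquad|\hat r-r_1|+|\hat s|=O(\delta)\quad\text{on }[T-d,T].\tag{4.7}$$

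At $t=T$ we have $\xi=1/\delta$. So (4.4), (A.1) and the choice of $\delta$ give

$$\hat r(T)\le r_1+H-\tfrac12H^{3/2}.\tag{4.8}$$

**Step 4: the rectangle $[m_0,m_*]\times[0,T]$.** Here $\hat S=\bar S$. We solve leftwards from $(\hat r,\hat s)$. We must also prescribe $s$ on the bottom side, where we take $s=0$, and $r$ on the top side.

On the top side we keep the old values for $m\le m_*-d_j$, where $d_j\to0$. Very near $Q_*$ we use the values of the local smooth solution with data $(\hat r,\hat s)$, so the data are compatible to all orders. We join the two parts by a smooth decreasing function whose slope tends uniformly to $-\infty$. This is possible by (4.7), (4.8) and Lemma 3.1.

The data on the right and top sides then have two properties.

- **(α)** Away from $Q_*$ they converge in $C^1$ to the old values.
- **(β)** If boundary points $Q_j$ tend to $Q_*$, then $r_t(Q_j)\to+\infty$ and all limit points of $r(Q_j)$ lie in $[r_1,r_1+H]$.

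On the top side we have used $r_t=-r_m/\mu_+$.

We next obtain a priori bounds. Fix a small box in the rectangle with corner $Q_*$. Within it, $r$ and $s$ take values carried from its right and top sides or from earlier times on $m=m_*$. For small $H_0$ the states in the box therefore lie in $\mathcal K_0$.

The $-$ characteristics emitted at times close to $T$ stay in the box. On them $s_t$ is bounded, for each $j$, by (4.2) and (4.7). On all other $-$ characteristics, $s$ and $s_t$ tend to zero uniformly, by (4.5) and (3.2). Hence

$$s,\ s_t\to0\quad\text{uniformly outside every neighbourhood of }Q_*.\tag{4.9}$$

Follow a $+$ characteristic to the left from a boundary point $Q$. If $Q$ is near $Q_*$, then $y_+(Q)>0$, so the denominator in (3.2) is at least $1$. Otherwise the characteristic avoids a neighbourhood of $Q_*$. By (α) and (4.9), its denominator then converges uniformly to that of the old wave, which has a positive lower bound.

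The first derivatives are thus bounded for each large $j$, and the smooth solution exists on the whole rectangle.

We claim that it converges to the old wave in $C^1$ away from $Q_*$. Take points converging to $(m,t)\ne Q_*$, and follow their $+$ characteristics forward to boundary points $Q_j$. Pass to a subsequence such that $Q_j\to Q$ and $r(Q_j)\to r^0$. By (4.9), the characteristics converge to the segment of slope $e^{-r^0}$ ending at $Q$.

If $Q\ne Q_*$, then (α) and (3.2) give convergence of $r$ and $r_t$ to the old values. If $Q=Q_*$, then (β) shows that the segment is the ray of the old centred wave carrying the value $r^0$. Since $y_+(Q_j)\to\infty$, (3.2) gives $r_t\to e^{r^0}/(m_*-m)$, which is again the old value. The claim follows.

**Step 5: conclusion.** The trace on $m=m_0$ converges in $C^1[0,T]$ to the old trace. Lemma A.1 extends the solution to $m\le m_0$, with $C^1$ convergence and a common bounded support. The pieces have equal traces on the separating lines, so by (3.1) they form a smooth solution.

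The old signal is constant on some interval $[0,t_1]$. Hence $(\hat r,\hat s)=\bar V$ up to the time $t_1+(m_*-m_0)e^{-\bar r}-o(1)$. By uniqueness, the initial data still equal $\bar V$ on $m\ge m_0$.

The new focus tends to $Q_*$. To the right of the layer, (3.3) gives $C^1$ convergence for $t\le T-\vartheta$. Thus we have a $\vartheta$-modification for large $j$.

Finally, the choice of $H_0$ used only (4.2), Lemma A.2 and (4.6). The first two are locally uniform in the coefficients. A small change of the coefficients adds a small multiple of $\kappa b'+\delta W$ to the error in (4.6). This proves the last assertion. ∎

**Lemma 4.1.** *For $0<\hat H<H$ and $\vartheta>0$, every configuration has a $\vartheta$-modification with the same entropy, the same foot, and height $\hat H$.*

*Proof.* Choose $t_1\in J_g$ with $g(t_1)=r_1+\hat H$. Take a smooth $\phi\ge0$, supported in $\{t\ge t_1,\ g'>0\}$ and positive on $(t_1,\max J_g]$. Replace $g'$ by $(1-a\phi)g'$ with $a$ small, and apply Lemma A.1. ∎

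**Corollary 4.1.** *For every $(r_0,0)\in\Gamma$ and $\epsilon>0$ there are $H_1,c,C>0$ with the following property. If $|r_1-r_0|\le H_1$ and $H\le H_1$, a bounded number of modifications moves the foot in either prescribed direction, by an amount in $[cH,CH]$, and preserves the height. The layers have amplitude at most $\epsilon$, and the tolerances $\vartheta$ are arbitrary.*

*Proof.* Fix $\nu\le c_*/200$. To move up, use a layer of type A and then Lemma 4.1.

To move down, first use a layer of type B. For small $H_1$, this lowers the foot by at least $0.9c_*H$ and leaves a height of at least $0.29H$. Each subsequent layer of type A multiplies the height by at least $1.04$ and raises the foot by at most $3\nu H$. After at most 32 of them the height is at least $H$, and Lemma 4.1 reduces it to $H$. ∎

## 5. Proof of the main theorems

### 5.1. Smooth solutions: Theorem 1.4

For small $H$, take a nondecreasing focusing signal of height $H$ and total rise at most $2H$. Continue it on $[T,2T]$ so that it returns to $\bar r$ with $|g'|\le CH/T$. Formula (3.3) then defines a smooth wave also for $m<m_0$, $0\le t\le T$. This is a configuration with $S=\bar S$, whose initial values of $r$ have total variation at most $4H$.

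Let $(r_*,0)$ be the point of $\Gamma$ with pressure $p_*$. Cover the compact arc from $\bar r$ to $r_*$ by finitely many of the neighbourhoods in Corollary 4.1, and take $H$ below all the corresponding thresholds. After finitely many moves the foot has passed $r_*$. The last signal then takes the value $r_*$ at a time before $T$.

The inserted layers have disjoint supports. Hence (1.3) holds if $H$, the amplitudes of the layers and the sum of the tolerances are small. Restrict to a slightly shorter time interval, return to Eulerian coordinates, and rescale $(x,t)$. Proposition 3.1(ii) gives $w_*\to\infty$. ∎

### 5.2. Generic data: Theorem 1.1

Let $I$ have rational endpoints and let $k\in\mathbb N$. Consider the data for which every entropy solution on $I\times[0,1/k)$ satisfies each of $p>k$, $w>k$ and $p<1/k$ on a set of positive measure. Let $\mathcal O_{I,k}$ be the interior of this set in $X$. It suffices to show that $\mathcal O_{I,k}$ is dense, since Baire's theorem then applies.

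Any datum can be changed slightly so as to be constant on a subinterval of $I$. For this constant state take two solutions from Theorem 1.4. One reaches $p>k$ and $w>k$, and the other reaches $p<1/k$.

For each of them choose a trapezoid as in Lemma 2.1. Its base should contain the initial perturbation, and its interior should contain the extreme point. Rescale and translate so that the bases are disjoint and lie in the subinterval, and the times are less than $1/k$. Insert the two initial perturbations.

For data close in $X$ to the resulting datum, Lemma 2.1 shows that every entropy solution is close in measure to the two smooth solutions on their trapezoids. The three inequalities therefore hold on sets of positive measure. So the resulting datum belongs to $\mathcal O_{I,k}$. ∎

### 5.3. Data of small variation: Theorem 1.2

Fix $p_*\ge1$, $\bar w=0$ and $\bar S$, and let $\bar p\to0$. We estimate the variation of the data built in Section 5.1.

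At a point $V_0=(P_0,w_0)\in\Gamma$ with $\bar p\le e^{P_0}\le p_*+1$, use the variables

$$P-P_0,\qquad Z(P_0,\bar S)(w-w_0),\qquad\mu_+(V_0,\bar S)\,m.$$

This preserves the form (3.1) and changes $r$ by an additive constant.

By the integral representation of the Bessel functions, $e/\rho$ is smooth in $\theta\ge0$, and $c_V(0)=3/2$ or $5/2$. As $P_0\to-\infty$, the rescaled coefficients therefore converge in $C^\infty_{\rm loc}$ to those of a polytropic gas. That gas also satisfies Proposition 3.1.

The rescaled systems thus form a precompact family, and Proposition 4.1 applies to each of its limit points. By the last assertion of that proposition, finitely many layers and one height $H$ suffice for all $\bar p\le1$. Each upward move increases $r$ by at least a fixed amount.

Since $r_*-\bar r=O(\log(1/\bar p))$, we obtain

$$TV(S_0)\le C\log(1/\bar p),\qquad TV(P_0)\le C,\qquad TV(w_0)\le C\bar\theta^{1/2},$$

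where $P_0,w_0,S_0$ now denote the initial data and $C$ depends on $p_*$ but not on $\bar p$. The density $\bar\rho$ is comparable to a positive power of $\bar p$. Hence

$$\|\mathbf u_0\|_\infty+TV(\mathbf u_0)+TV(v_0)\le C\big(\bar\rho\log(1/\bar p)+\bar\theta^{1/2}\big)\to0.$$

For $p_*=k$ choose $\bar p_k\downarrow0$ so that this quantity is at most $2^{-k}\epsilon/20$, and use layers of amplitude at most $\epsilon/2$. Rescale the $k$-th solution so that the base of its trapezoid lies in $(2^{-k},2^{1-k})$ and its time is less than $1/k$.

Join consecutive constant states by smooth monotone pressure profiles with $v=0$ and $S=\bar S$. Continue by a constant to the right, and reflect across $x=0$. These data satisfy the stated bounds.

By Lemma 2.1, every entropy solution near the origin coincides with the $k$-th smooth solution on its trapezoid, for all large $k$. Since $E\ge p$, it is unbounded. ∎

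### 5.4. Formation of vacuum: Theorem 1.3

Choose $p_k\downarrow0$ and small amplitudes $\epsilon_k\downarrow0$. Start from the first configuration of Section 5.1. At stage $k$, reduce the height by Lemma 4.1. Then use finitely many downward moves, with layers of amplitude at most $\epsilon_k$, to bring the pressure at the foot below $p_k$.

At the end of stage $k$ there is a point $(m_k,t_k)$ with $t_k<T$ at which $p\le p_k$. Choose all tolerances with small total sum, and those after stage $k$ with sum less than $\min\{1,T-t_k\}$.

The layers have disjoint supports in a bounded interval and amplitudes tending to zero. So the entropies converge uniformly. The functions $V$ and $V_t$ converge uniformly on $\mathbb R\times[0,T']$ for each $T'<T$, and by (3.1) so does $V_m$. The limit is a $C^1$ solution of (3.1) with continuous entropy.

The Eulerian maps converge in $C^1_{\rm loc}$. The limit is therefore a continuous, entropy-conserving weak solution of (1.1), with $p,v\in C^1$ and data satisfying (1.3).

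At $(m_k,t_k)$ its pressure is at most $3p_k$. Since $S$ is bounded, $\rho\to0$ along this sequence. The $m_k$ are bounded, and $t_k\to T$ because $V$ is bounded on each shorter strip. ∎

### 5.5. The polytropic gas

For the classical gas, (3.1) holds with $w=v$, $Z=\rho c_s/p$ and $\mu_\pm=\pm1/(\rho c_s)$. Proposition 3.1 is immediate, so Sections 3, 4, 5.1 and 5.4 are unchanged.

The main field again has a convex range. Lemma 2.1 holds for solutions with $|v|\le B$, with constants depending on $B$, since then $|\mathbf F|\le C_B|\mathbf u|$. In Sections 5.2 and 5.3, take the $k$-th smooth solution to reach $v>k$ and use $B=k$. This proves Remark 1.1.

## 6. Conclusions

The existence theorems for bounded data that hold for two equations have no analogue for the Synge gas, or for the full polytropic gas. The cause is the dependence of the acoustic impedance on the entropy, which is absent for massless particles.

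Two questions remain open here. We do not exclude unbounded solutions of locally finite energy. We also do not decide whether blow-up is possible for data of finite variation that are bounded away from vacuum, since our singular examples need entropy of infinite variation.

## Appendix 1: Estimates for the evolution in the mass variable

We use the classical theory of strictly hyperbolic quasilinear systems in two variables [15]. Smooth data on a non-characteristic line, with compatible boundary values for the incoming Riemann invariants, give a unique local smooth solution. It continues as long as its values stay in a compact set and its first derivatives stay bounded.

**Lemma A.1.** *Let $V$ be a smooth solution of (3.1) on $(-\infty,m_0]\times[0,T]$, with $V=\bar V$ and $S=\bar S$ for $m\ll0$. Let smooth functions $V_j^0$ converge to $V(m_0,\cdot)$ in $C^1[0,T]$. For large $j$ there are smooth solutions $V_j$ with traces $V^0_j$, equal to $\bar V$ on a common half-strip, such that $V_j\to V$ in $C^1$.*

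*Proof.* Extend $V$ smoothly to all $t\in\mathbb R$, equal to $\bar V$ outside a compact set. The residual $f=V_m+AV_t$ has compact support and vanishes for $0\le t\le T$. Extend the differences $V_j^0-V(m_0,\cdot)$ to $C^1$-small smooth functions supported in $[-1,T+1]$. Solve $\partial_mV_j+A(V_j,S)\partial_tV_j=f$ with these data.

The difference $U=V_j-V$ satisfies

$$U_m+A(V_j,S)U_t=(A(V,S)-A(V_j,S))V_t.$$

Integrate this equation and its $t$-derivative along characteristics. On any fixed $m$-interval this gives $\|U\|_{C^1}\le C\|U(m_0,\cdot)\|_{C^1}$, and hence existence and convergence.

To the left of the supports of $f$ and $S-\bar S$, the invariants $r$ and $s$ are transported with slopes bounded away from zero. Their perturbations leave $[0,T]$ within a fixed distance. From there on continue $V_j$ by $\bar V$. ∎

**Lemma A.2.** *Let $\Sigma$ be a layer on $[0,L]$, let $\mathcal K\subset\mathbb R^2$ be compact, and let $V_0\in\mathcal K$. There are $a_0,\ell,C>0$ with the following property. Let $V^0(\xi)$ be smooth with $V^0(\xi_0)\in\mathcal K$, and let $a_1,a_2$ be the suprema of $|V^0_\xi|$ and $|V^0_{\xi\xi}|$ on $|\xi-\xi_0|\le\ell$. If $a_1\le a_0$, the solution of $V_m+A(V,\Sigma)V_\xi=0$ with $V(L,\cdot)=V^0$ exists near $[0,L]\times\{\xi_0\}$. On this segment*

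$$|V-V^0(\xi_0)|\le Ca_1,\qquad|V_\xi-V^0_\xi(\xi_0)|\le C(a_1^2+a_2),\tag{A.1}$$

$$|V_\xi-\mathcal Y|\le C\big(a_1+|V^0(\xi_0)-V_0|\big)(a_1+a_2),\tag{A.2}$$

*where $\mathcal Y$ solves (3.4) with $\mathcal Y(L,\cdot)=V^0_\xi$.*

*Proof.* Work in a trapezoid whose sides have slopes exceeding $|\mu_\pm|$ on a neighbourhood of $\mathcal K$. The derivative $U=V_\xi$ satisfies

$$U_m+AU_\xi=O(|U|^2),\qquad(U_\xi)_m+A(U_\xi)_\xi=O(|U||U_\xi|+|U|^3).$$

Multiply by the left eigenvectors $(1,\pm Z)$ and apply Gronwall's inequality along characteristics. For small $a_0$ this gives $|U|\le Ca_1$ and $|U_\xi|\le C(a_2+a_1^3)$. Existence follows, and integration in $m$ gives (A.1).

Finally, $U-\mathcal Y$ solves (3.4) with zero data and a source $O(|V-V_0||U_\xi|+|U|^2)$. This gives (A.2). ∎

## Appendix 2: Proof of Proposition 3.2

**Step 1: piecewise constant layers.** We first use slabs of constant entropy and width $1/(\mu_+-\mu_-)$, with $\mathcal Y=(\dot P,\dot w)$ continuous across the interfaces. Put

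$$\zeta=\tfrac12\log\frac{Z(P_0,\Sigma)}{Z(P_0,\bar S)},\qquad\phi_\pm=Z^{-1/2}\dot P\pm Z^{1/2}\dot w.$$

By Proposition 3.1(i), all sufficiently small values of $\zeta$ of at least one sign are attained with $|\Sigma-\bar S|\le\epsilon$.

Use the time $\xi-\int\mu_+dm$, and let $z$ denote delay by one unit. Crossing a slab leftwards multiplies $(\phi_+,\phi_-)$ by $\Delta$. Crossing an interface with $\zeta_{\rm right}-\zeta_{\rm left}=q$ multiplies it by $B(q)$. Here

$$\Delta=\begin{pmatrix}1&0\\0&z\end{pmatrix},\qquad B(q)=\begin{pmatrix}\cosh q&\sinh q\\ \sinh q&\cosh q\end{pmatrix}.$$

Up to a time shift and a fixed factor in the second component, $\mathcal LY=(\mathsf a(z)Y,\mathsf b(z)Y)$, where $\mathsf a,\mathsf b$ are polynomials. They satisfy $|\mathsf a|^2-|\mathsf b|^2=1$ on $|z|=1$, and $\mathsf a(1)=1$. Put $\mathcal T=1/\mathsf a$ and $\mathcal R=\mathsf b/\mathsf a$. Let $\|\cdot\|_1$ and $\|\cdot\|_\infty$ denote the norms of the sequence of Taylor coefficients.

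**Step 2: many weak cells.** A cell has matrix

$$\mathsf M=B(\beta q_0)\Delta B(\beta q_1)\Delta B(\beta q_2)\Delta B(\beta q_3),$$

where $\beta$ is small and $(q_i)=(1,-2,2,-1)$ for type A, $(q_i)=(1,1,-1,-1)$ for type B. In the norm $\|\cdot\|_1$, its off-diagonal entries are $O(\beta)$, and

$$\mathsf M_{11}=1+\beta^2K+O(\beta^3),\qquad K=\tfrac12\sum q_i^2+\sum_{i<k}q_iq_kz^{k-i}.$$

Thus

$$K_A=5-8z+4z^2-z^3,\qquad K_B=2+z-2z^2-z^3.$$

Fix $\tau>0$. The layer consists of a jump $\beta$, then $N=\lfloor\tau/\beta^2\rfloor$ cells, then a jump $-\beta$, all separated by long gaps. Then $0\le\zeta\le3\beta$. Reversing all jumps changes only the sign of $\mathsf b$, so either sign of $\zeta$ may be used.

Build the layer from the right. Adding an element $\mathsf M$ after a gap of $n$ slabs replaces $\mathcal T$ and $\mathcal R$ by

$$\frac{\mathcal T}{\mathsf M_{11}}\sum_{k\ge0}\varrho^kz^{kn},\qquad\frac{\mathsf M_{21}}{\mathsf M_{11}}+\frac{\det\mathsf M}{\mathsf M_{11}^2}\,\mathcal Rz^n\sum_{k\ge0}\varrho^kz^{kn},\qquad\varrho=-\frac{\mathsf M_{12}}{\mathsf M_{11}}\mathcal R.$$

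By induction, $\mathcal T$ and $\mathcal R$ are analytic near the closed unit disc and bounded there by $1$. Hence $|\varrho|\le C\beta$ on the disc. Also $\det\mathsf M$ is a power of $z$.

We use the following observation. If the coefficients of each $X_k$ tend to zero and $\sum\|X_k\|_\infty<\infty$, then

$$\Big\|\sum_kX_kz^{kn}\Big\|_\infty\to\max_k\|X_k\|_\infty\quad\text{as }n\to\infty.$$

Let $\mathcal P$ be the product of the factors $1/\mathsf M_{11}$ added so far, and put $\mathcal E=\max\{\|\mathcal R\|_\infty,\|\mathcal T-\mathcal P\|_\infty\}$. Taking each new gap long enough, we obtain

$$\mathcal E_{\rm new}\le\max\{C\beta,\ (1+C\beta^2)\mathcal E\}+\beta^3.$$

After $N+2$ steps, $\mathcal E\le C_\tau\beta$. Moreover $\mathcal P\to e^{-\tau K}$ in $\|\cdot\|_1$. Therefore

$$\|\mathcal T-e^{-\tau K}\|_\infty+\|\mathcal R\|_\infty\to0\quad\text{as }\beta\to0.\tag{A.3}$$

**Step 3: the limiting coefficients.** For type A write $e^{-K_A/8}=e^{-5/8}\sum c_jz^j$. Differentiation gives

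$$jc_j=c_{j-1}-c_{j-2}+\tfrac38c_{j-3}.$$

So $c_0=c_1=1$, $c_2=0$, and $|c_j|\le19/24$ for $j\ge3$. Note that $e^{5/8}<1.87$.

For type B write $e^{-K_B}=e^{-2}\sum c_jz^j$. Then

$$jc_j=-c_{j-1}+4c_{j-2}+3c_{j-3},$$

and $c_0,\dots,c_7$ are

$$1,\quad-1,\quad\tfrac52,\quad-\tfrac76,\quad\tfrac{49}{24},\quad\tfrac{19}{120},\quad\tfrac{541}{720},\quad\tfrac{865}{1008}.$$

By the recurrence, $|c_j|<1$ for $j\ge8$. Thus $c_2$ is the strict maximum.

Fix $\tau$ slightly below $1/8$ for type A, and slightly above $1$ for type B. The ratio of the first two coefficients of $e^{-\tau K}$ is then $8\tau<1$ for type A, and $-\tau<-1$ for type B.

**Step 4: the profiles.** Take $\beta$ small, and then $\eta'>0$ small. For $j\in\mathbb Z$ put

$$F_j=f_0\delta_{j0}+f_1\delta_{j1}+\eta'W(j),\qquad(Y_j)=\mathcal T*(F_j),\qquad(G_j)=\mathcal R*(F_j).$$

For type A, choose $f_0,f_1$ so that $Y_0=Y_1=1$. As $\eta'\to0$,

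$$f_0\to1/\mathcal T_0,\qquad f_1\to(1-\mathcal T_1/\mathcal T_0)/\mathcal T_0>0.$$

By (A.3) and Step 3, $Y_j\le0.9$ for all other $j$, and $1<\sum Y_j=\sum F_j<1.88$.

For type B, take $f_1=0$ and choose $f_0>0$ so that $Y_2=1$. Then $Y_j\le0.9$ for $j\ne2$ and $\sum Y_j<3.1$. Moreover $\sum_{j<2}Y_j$ is bounded above by an absolute negative constant.

In both cases $F_j\ge\eta'W(j)$, $Y_j=O(W(j))$, $|G_j|\le C\beta$, and $\sum_{j<0}|Y_j|=O(\eta')$.

Choose a smooth $\Phi\ge0$, supported in $[-\nu,1+\nu]$, equal to $1$ exactly on $[\nu,1-\nu]$, and with $\sum_j\Phi(\xi-j)=1$. Set $Y(\xi)=\sum Y_j\Phi(\xi-j)$, and define $F,G$ in the same way. Then $\mathsf aY=F$ and $\mathsf bY=G$.

We have $J=[\nu,2-\nu]$ for type A and $J=[2+\nu,3-\nu]$ for type B. For small $\nu$, and $\eta'$ much smaller than $\nu$, properties (a)–(c) follow. We may arrange $|G|\le\eta/2$.

**Step 5: smoothing.** Keep $Y$ fixed, and replace each jump of $\Sigma$ by a smooth monotone transition of length $\nu'$. The coupling terms in (3.4) have bounded integral in $m$. Hence $\mathcal Y$ and its $\xi$-derivatives remain $O(W)$, uniformly in $\nu'$. By (3.4), crossing a transition changes $\mathcal Y$ by $O(\nu')W$. So $F$ and $G$ change by $O(\nu')W$, and (b) persists for small $\nu'$. ∎
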